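\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\maxcut}{\mathrm{maxcut}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\GapCut}{\textsc{GapCut}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title{Tight Running-Time Lower Bounds for Dense Max-Cut and Free Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum cut of an $n$-vertex graph can be approximated within $\eps n^2$ in time $\poly(n)\cdot 2^{O(1/\eps^2)}$. Known reductions rule out only the exponent $o(1/\eps)$. We close this gap: under Gap-ETH, the exponent $1/\eps^2$ is optimal up to a constant factor. More generally, approximating the maximum cut within a factor $1\pm\eps$ in graphs of average degree $d$ takes time $2^{\Theta(\min\{n,\,n/(d\eps^2)\})}$. Our second result covers every alphabet size: estimating the value of a free game with $q$ answers within $\eps$ takes time $2^{\Theta(\log^2 q/\eps^2)}$. Finally, we obtain $2^{\Omega(1/\eps^2)}$ lower bounds for the cut norm, minimum bisection and correlation clustering. Under ETH, all bounds hold with a polylogarithmic loss in the exponent. Our reductions turn a sparse instance into a dense, noisy hidden-partition instance without knowing the partition.
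\end{abstract}

\section{Introduction}

Many NP-hard optimization problems become easy to approximate on dense inputs. One samples a few variables, tries all their assignments, and extends each assignment greedily. The running time is exponential in the sample size, and the sample size is governed by the $1/\eps^2$ cost of estimating a mean within $\eps$. This work asks whether every algorithm must pay that cost in its exponent. Our main example is Max-Cut, where the goal is to split the vertices into two parts so that as many edges as possible cross.

Approximation schemes for dense Max-Cut go back to \cite{AKK99,FdlV96,GGR98}. The best running time for additive error $\eps n^2$ is $\poly(n)\cdot2^{O(1/\eps^2)}$ \cite{FK99,MS08,Yar14}. On the hardness side, \cite{Yar14} recorded a $2^{\Omega(1/\sqrt\eps)}$ lower bound under the Exponential Time Hypothesis (ETH). Its gap version, Gap-ETH, gives $2^{\Omega(1/\eps)}$ by treating a sparse gap instance as a dense one. Jain, Koehler and Risteski \cite{JKR19} reach $2^{\Omega(1/\eps^2)}$ when the error is $\eps n\|A\|_F$, where $A$ is the weight matrix. Their instances are sparse, and for error $\eps n^2$ they give only the exponent $1/\eps$. For larger alphabets, Aaronson, Impagliazzo and Moshkovitz \cite{AIM14} left open the same gap between $1/\eps$ and $1/\eps^2$.

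We show that the algorithms are optimal. Our instances resemble those of Garg, He and Papakonstantinou \cite{GHP26}, who proved query and memory lower bounds for additive error $\eps n^2$ by making a sparse hidden-partition problem dense and noisy. They do not study running time. Throughout, running times are stated up to a polynomial factor in the input size.\footnote{Our lower bounds are conditional, as they must be unless one proves $\mathrm P\ne\mathrm{NP}$. The reductions are randomized, so both hypotheses are taken against randomized algorithms. Under ETH, an exponent $X$ becomes $X/\poly\log X$.}

\subsubsection*{A tight bound for Max-Cut at every density}

We first consider simple unweighted graphs. The algorithm only has to estimate the value of the maximum cut, so the bound also applies to finding a cut.

\paragraph{Theorem 1 (Informal -- restated as Theorem~\ref{thm:cut} and Corollary~\ref{cor:cut}).}
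\emph{Under Gap-ETH, estimating the maximum cut within $\eps n^2$ requires time $2^{\Omega(1/\eps^2)}$. In graphs of average degree $d$, estimating it within a factor $1\pm\eps$ requires time $2^{\Omega(\min\{n,\,n/(d\eps^2)\})}$.}

\medskip
Both bounds are tight. For the second, Bender and Krauthgamer \cite{BK26} recently showed that $O(n/(d\eps^2))$ sampled vertices determine the value within $1\pm\eps$, and one can search the sample exhaustively. The closest earlier lower bound \cite{FLP16} gives the dependence on $n/d$ for fixed $\eps$.

\subsubsection*{A tight bound for free games over every alphabet}

In a free game, two players receive independent uniform questions and answer without communicating. Equivalently, it is a constraint satisfaction problem on a complete bipartite graph. The value of a game of size $n$ can be estimated within $\eps$ in time $n^{O(\log n/\eps^2)}$ \cite{AIM14,BH13}. Birthday repetition gives a lower bound of $n^{\tilde\Omega(\log n/\eps)}$ under ETH \cite{AIM14}; see also \cite{MR17}.

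\paragraph{Theorem 2 (Informal -- restated as Theorem~\ref{thm:game} and Corollary~\ref{cor:game}).}
\emph{Under Gap-ETH, estimating the value of a free game with $q\ge2$ answers within $\eps$ requires time $2^{\Omega(\log^2q/\eps^2)}$. In particular, for every constant $\delta>0$ and all small $\eps\ge n^{-1/4+\delta}$, it requires time $n^{\Omega(\log n/\eps^2)}$.}

\medskip
This matches the upper bound (Proposition~\ref{prop:upper}). The range of $\eps$ is essentially complete, because exhaustive search takes time $2^{O(\sqrt n)}$.

We recall a recent preprint of Golowich \cite{Gol26} that proves the bound $n^{(\log n/\eps^2)^{1-o(1)}}$ under ETH for $\eps\ge2^{-o(\sqrt{\log n})}$. We cite it from memory and have not compared the constructions; credit for the exponent $2$ in that range belongs there. That statement lets the alphabet grow and does not yield Theorem~1. Theorem~2 also covers polynomially small errors and constant alphabets, and under Gap-ETH it loses only a constant factor in the exponent.

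\subsubsection*{Lower bounds for other dense problems}

\paragraph{Theorem 3 (Informal -- restated as Theorem~\ref{thm:other}).}
\emph{Under Gap-ETH, estimating the cut norm, the minimum bisection size or the correlation clustering cost within $\eps n^2$ requires time $2^{\Omega(1/\eps^2)}$.}

\medskip
Each of these problems can be solved in time $2^{\tilde O(1/\eps^2)}$ \cite{FK99,BBC04,Yar14}, so these exponents are optimal up to logarithmic factors.

\subsection{Our techniques}

\subsubsection{Replacing sparsity by noise}

There are two ways for a partition to gain $\eps n^2$. An $\eps$ fraction of the pairs can carry exact constraints, or every pair can carry a constraint with bias $\eps$. The streaming lower bound of \cite{KKS15} uses few exact constraints. The key step of \cite{GHP26} is to switch to many noisy ones. A noisy constraint carries only $\Theta(\eps^2)$ bits about the hidden partition, so $n/\eps^2$ of them play the role of $n$ exact constraints.

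The same accounting locates the loss in the known reductions. A hard instance on $N$ variables has $\Theta(N)$ exact constraints among $N^2$ pairs, which gives $\eps=1/N$. If we could spread these $N$ bits over all pairs as noisy constraints, we would have $\eps^2N^2=N$, that is, $\eps=1/\sqrt N$. This is the bound we want. This design resembles that of \cite{GHP26}, but none of their lemmas applies directly. They sample edges from a known hidden partition, and a reduction does not know the optimal cut.

\subsubsection{Planting a partition that we do not know}

We draw the noise first and let part of the partition be chosen afterwards. Fix $D$ edges of a sparse graph and a cut $x$ that cuts $t$ of them. Create a new vertex $y$, give each edge $uv$ a random sign $s$, and join $y$ to $u$ with sign $s$ and to $v$ with sign $-s$. An uncut edge cancels out, so $y$ sees a sum of $t$ independent signs. By siding with the majority, $y$ gains $\Theta(\sqrt t)$.

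For $t=\Theta(D)$, the edges at $y$ now have average bias $\Theta(1/\sqrt D)$ toward the extended partition. The one bit chosen by $y$ pays for $D$ noisy constraints, as the accounting predicts. The gain also increases with $t$, so the best extended partition reveals the maximum cut. Only $O(N)$ new vertices are needed for this to hold for all $2^N$ cuts at once.

Analytically, this step is a random embedding of $\ell_2$ into $\ell_1$ of proportional dimension \cite{FLM77}. Such embeddings have been used to prove hardness of matrix norms \cite{BRS15,BGGLT19}, and random-like dense padding appears in \cite{AA07}. What we add is the simultaneous control of the number of vertices, the entries and the density.

\subsubsection{Larger alphabets}

An answer of $k$ bits should pay for $k/\eps^2$ noisy constraints. We let the first player report an assignment in $m=\Theta(N/k)$ blocks of $k$ bits. The second player picks the best of $2^k$ Gaussian tests, whose variance encodes the cut. This gives bias $\sqrt{k/m}=\Theta(k/\sqrt N)$. Payoffs must be bounded, so we clip them at a constant. The main step is to show that no strategy can exploit the clipping.

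\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$, and $\log$ is to base $2$.

\paragraph{Concentration bounds.} We use three standard inequalities.

\begin{proposition}[McDiarmid's inequality]\label{prop:mcd}
If $f$ depends on $r$ independent variables and changing one of them changes $f$ by at most $a$, then $\Pr[|f-\E f|\ge u]\le2\exp(-2u^2/(ra^2))$.
\end{proposition}

\begin{proposition}[Chernoff bound]\label{prop:chernoff}
If $X$ is a sum of independent bits, $\E X\le\mu$ and $0<u\le\mu$, then $\Pr[|X-\E X|\ge u]\le2\exp(-u^2/(3\mu))$.
\end{proposition}

\begin{proposition}[Gaussian concentration]\label{prop:gauss}
If $f$ is an $\ell$-Lipschitz function of a standard Gaussian vector, then $\Pr[|f-\E f|\ge u]\le2\exp(-u^2/(2\ell^2))$.
\end{proposition}

Let $\kappa(t)$ be the expected absolute value of a sum of $t$ uniform signs. Let $\gamma_q$ be the expected maximum of $q\ge2$ independent standard Gaussians. It is standard that, for an absolute constant $c_0>0$,
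\begin{equation}\label{eq:standard}
\bigl|\kappa(t)-\sqrt{2t/\pi}\bigr|\le1
\qquad\text{and}\qquad
\gamma_q\ge c_0\sqrt{\log q}.
\end{equation}

\paragraph{Max cut.} For nonnegative weights $w$ and $z\in\{\pm1\}^n$, let $\cut_w(z)=\sum_{u<v}w_{uv}(1-z_uz_v)/2$ and $\maxcut(w)=\max_z\cut_w(z)$. For a multigraph $J$, let $\mc(J)\in[1/2,1]$ be the largest fraction of its edges that can be cut.

\paragraph{Free games.} A free game consists of question sets $I,I'$, answer sets $A,A'$ and a payoff $V:I\times I'\times A\times A'\to[0,1]$. Its size is $|I||I'||A||A'|$. Its value is
\[
\omega(V)=\max_{f:I\to A,\ g:I'\to A'}\ \E_{i,j}\,V(i,j,f(i),g(j)),
\]
where $i$ and $j$ are independent and uniform. We call the players Alice and Bob.

\paragraph{Hypotheses.} ETH \cite{IPZ01} says that 3SAT on $N$ variables and $O(N)$ clauses has no $2^{o(N)}$-time algorithm. Gap-ETH \cite{Din16,MR17} says the same for distinguishing satisfiable formulas from those in which every assignment violates a fixed positive fraction of the clauses.

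An instance of $\GapCut$ is a number $\alpha\in[1/2,1]$ and a loopless multigraph $J$ with $N$ vertices, $M$ edges and all degrees between $1$ and $\Delta$. Thus $N/2\le M\le\Delta N/2$. In the YES case $\mc(J)\ge\alpha$, and in the NO case $\mc(J)\le\alpha-\eta$. The linear-size gap-preserving reductions to bounded-degree Max-Cut \cite{PY91,BK99}, together with the quasilinear PCP theorem \cite{Din07} in the case of ETH, give the following.

\begin{proposition}\label{prop:source}
There are constants $\Delta$ and $\eta\in(0,1/2)$ such that, under Gap-ETH, $\GapCut$ has no $2^{o(N)}$-time algorithm. Under ETH, it has no $2^{N/\log^CN}$-time algorithm for some constant $C$.
\end{proposition}

We fix these $\Delta$ and $\eta$. Hidden constants may depend on them, and $N$ is sufficiently large.

\section{Tight running-time lower bound for Max-Cut}\label{sec:cut}

The reduction has two parameters. The parameter $D$ sets the bias of the edges, and $t$ sets the number of copies of each vertex.

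\begin{theorem}\label{thm:cut}
There are constants $D_0,t_0,c>0$ and a randomized $\poly(N,t)$-time algorithm with the following property. Given a $\GapCut$ instance and integers $D_0\le D\le M$ and $t\ge t_0$, it outputs a number $\tau$ and a simple graph $G$ with $\Theta(tN)$ vertices. With probability at least $0.95$, the graph has $\Theta(t^2ND)$ edges and
\[
\maxcut(G)\ \begin{cases}\ \ge\ \tau+c\,t^2N\sqrt D&\text{in the YES case,}\\ \ \le\ \tau-c\,t^2N\sqrt D&\text{in the NO case.}\end{cases}
\]
\end{theorem}

\begin{corollary}\label{cor:cut}
Assume Gap-ETH. Let $D$ and $t\le2^{\sqrt N}$ be any efficiently computable choice of parameters in Theorem~\ref{thm:cut}, and let $\eps=c'/\sqrt D$ for a small constant $c'>0$. On graphs with $n=\Theta(tN)$ vertices and average degree $d=\Theta(tD)$, no algorithm estimates the maximum cut within a factor $1\pm\eps$ in time $\poly(n)\cdot2^{o(n/(d\eps^2))}$. Moreover, no algorithm estimates the maximum cut within $\eps n^2$ for all $\eps$ in time $\poly(n)\cdot2^{o(1/\eps^2)}$.
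\end{corollary}

\begin{proof}
Since $\maxcut(G)=O(t^2ND)$, an estimate within a factor $1\pm\eps$ decides the $\GapCut$ instance. Also $n/(d\eps^2)=\Theta(N)$, so the first claim follows from Proposition~\ref{prop:source}. For the second, take $D=M$. The gap is then $\Omega(n^2/\sqrt N)$, so additive error $\eps n^2$ with a suitable $\eps=\Theta(1/\sqrt N)$ decides the instance.
\end{proof}

Varying $D$ and $t$ covers the range $1/\eps^2\lesssim d\lesssim n$. Taking $t=t_0$ gives the bound $2^{\Omega(n)}$ at $\eps=\Theta(1/\sqrt d)$, and hence at all smaller $\eps$. This accounts for the minimum in Theorem~1.

\subsection{The noisy instance}

Add fewer than $D$ disjoint edges on new vertices, so that $D$ divides the number of edges. All these edges can be cut, and their addition at most doubles $M$. Update $N$, $M$ and $\alpha$ accordingly. The NO case now has $\mc(J)\le\alpha-\eta/2$, and still $N\le2M$. Set
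\[
\zeta=\eta/20,\qquad \Lambda=\lceil16/\zeta^2\rceil,\qquad D_0=\lceil(200/\zeta)^2\rceil .
\]

Orient the edges of $J$ arbitrarily, and partition them uniformly at random into blocks $E_1,\dots,E_{M/D}$ of size $D$. For each block $b$, create a set $Y_b$ of $\Lambda D$ new vertices. For every $y\in Y_b$ and $e\in E_b$, draw an independent uniform sign $s_{y,e}$. Define $B_y\in\mathbb Z^N$ by
\[
\langle B_y,x\rangle=\sum_{e=(u,v)\in E_b}s_{y,e}\,(x_u-x_v).
\]
The entries of $B_y$ lie in $[-\Delta,\Delta]$ and sum to zero. Let
\[
\Phi(x)=\sum_b\sum_{y\in Y_b}|\langle B_y,x\rangle|,
\qquad
\Phi^*=\max_{x\in\{\pm1\}^N}\Phi(x).
\]

\begin{lemma}\label{lem:phi}
With probability at least $0.98$,
\[
\left|\frac{\Phi^*}{\Lambda M\sqrt D}-\sqrt{\frac{8\,\mc(J)}{\pi}}\right|\le2\zeta .
\]
\end{lemma}

\begin{proof}
Condition on the partition into blocks. Let $t_b(x)$ be the number of edges of $E_b$ cut by $x$. For $y\in Y_b$, the quantity $\langle B_y,x\rangle$ is twice a sum of $t_b(x)$ uniform signs. By \eqref{eq:standard},
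\begin{equation}\label{eq:mean}
\Bigl|\E_s\Phi(x)-\sqrt{8/\pi}\;\Lambda D\sum_b\sqrt{t_b(x)}\Bigr|\le2\Lambda M .
\end{equation}
The function $\Phi(x)$ depends on $\Lambda MD$ signs, each of which changes it by at most $4$. Proposition~\ref{prop:mcd} gives
\[
\Pr\bigl[|\Phi(x)-\E_s\Phi(x)|\ge\zeta\Lambda M\sqrt D\bigr]\le2e^{-\zeta^2\Lambda M/8}\le2e^{-2M}.
\]
There are at most $4^M$ cuts, so with probability $1-o(1)$ no cut has such a deviation.

Put $\mu=D\cdot\mc(J)\ge D/2$. By concavity, every $x$ satisfies $\sum_b\sqrt{t_b(x)}\le(M/D)\sqrt\mu$. For the other direction, fix a maximum cut $x^*$ before drawing the blocks. Each $t_b(x^*)$ is hypergeometric, with mean $\mu$ and variance at most $D/4$. Hence
\[
\E\bigl|\sqrt{t_b(x^*)}-\sqrt\mu\bigr|\le\frac{\E|t_b(x^*)-\mu|}{\sqrt\mu}\le1 .
\]
By Markov's inequality, $\sum_b\sqrt{t_b(x^*)}\ge(M/D)(\sqrt\mu-100)$ with probability at least $0.99$.

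Substituting both bounds into \eqref{eq:mean} shows that $\max_x\E_s\Phi(x)$ is within $200\Lambda M\le\zeta\Lambda M\sqrt D$ of $\Lambda M\sqrt{8\mu/\pi}$. The lemma follows.
\end{proof}

Let $\varphi=\sqrt{8\alpha/\pi}-\eta/5$. Since $\sqrt\alpha-\sqrt{\alpha-\eta/2}\ge\eta/4$ and $\sqrt{8/\pi}>1.59$, the event of Lemma~\ref{lem:phi} implies
\begin{equation}\label{eq:gap}
\frac{\Phi^*}{\Lambda M\sqrt D}\ \begin{cases}\ \ge\ \varphi+\eta/11&\text{in the YES case,}\\ \ \le\ \varphi-\eta/11&\text{in the NO case.}\end{cases}
\end{equation}

\subsection{From signs to a weighted graph}

We remove the negative signs by placing each block inside a clique. Let $X_b$ be the set of endpoints of $E_b$. Add a set $Z_b$ of $|X_b|+|Y_b|$ new balancing vertices, and put $U_b=X_b\cup Y_b\cup Z_b$. For distinct vertices of $U_b$, define
\[
w^b_{yu}=w^b_{uy}=1-B_y(u)/\Delta\quad(y\in Y_b,\ u\in X_b),
\qquad w^b_{uv}=1\quad\text{for all other pairs.}
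\]
Set $w^b=0$ on the remaining pairs, and let $w=\frac1{2\Delta}\sum_bw^b$.

\begin{lemma}\label{lem:weighted}
The weights $w$ lie in $[0,1]$. The graph has $\Theta(M)$ vertices and total weight $W=\Theta(MD)$, and
\[
\maxcut(w)=\frac W2+\frac1{8\Delta}\sum_b|U_b|+\frac{\Phi^*}{4\Delta^2}.
\]
If $D=M$, the maximum is attained by a bisection.
\end{lemma}

\begin{proof}
Each $w^b_{uv}$ lies in $[0,2]$, and each vertex belongs to at most $\Delta$ of the sets $U_b$. So $w_{uv}\in[0,1]$. We have $2\Lambda D\le|U_b|\le2(\Lambda+2)D$, which gives the vertex count. The entries of each $B_y$ sum to zero, so $W=\frac1{2\Delta}\sum_b\binom{|U_b|}2=\Theta(MD)$.

Let $z$ be a cut, let $x$ be its restriction to the vertices of $J$, and put $S_b=\sum_{u\in U_b}z_u$. Then
\[
-2\Delta\sum_{u<v}w_{uv}z_uz_v=\sum_b\frac{|U_b|-S_b^2}2+\frac1\Delta\sum_yz_y\langle B_y,x\rangle .
\]
The last sum is at most $\Phi^*$, with equality for a suitable choice of $x$ and the $z_y$. Given this choice, the vertices of $Z_b$ can make $S_b=0$ in every block. The formula now follows from $\cut_w(z)=\frac12(W-\sum_{u<v}w_{uv}z_uz_v)$. If $D=M$, then $U_1$ contains every vertex, so $S_1=0$ means that $z$ is a bisection.
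\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
By \eqref{eq:gap} and Lemma~\ref{lem:weighted}, we can compute a number $\tau_0$ such that $\maxcut(w)\ge\tau_0+g$ in the YES case and $\maxcut(w)\le\tau_0-g$ in the NO case, where
\[
g=\frac{\eta\Lambda M\sqrt D}{44\Delta^2}\le W .
\]

Replace each vertex by $t$ copies. Copies of distinct vertices $u,v$ get weight $w_{uv}$, and copies of the same vertex get weight $0$. The maximum cut of this blow-up is exactly $t^2\maxcut(w)$. Indeed, keeping all copies together attains this value. Conversely, given a cut of the blow-up, pick one copy of each vertex at random; the resulting cut of $w$ has expected value $1/t^2$ times as large.

Form $G$ by including each pair independently, with probability equal to its weight. The size of a fixed cut is a sum of independent bits with mean at most $t^2W$. By Proposition~\ref{prop:chernoff}, it deviates from its mean by $t^2g/2$ with probability at most
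\[
2\exp\bigl(-t^2g^2/(12W)\bigr)=\exp(-\Omega(t^2M)).
\]
The same bound holds for the number of edges. There are $2^{O(tM)}$ cuts. So for $t\ge t_0$, with probability $1-o(1)$, every cut and the number of edges are within $t^2g/2$ of their means. The theorem follows with $\tau=t^2\tau_0$.
\end{proof}

\section{Tight running-time lower bound for free games}\label{sec:game}

\begin{theorem}\label{thm:game}
There are a constant $c>0$ and a randomized $\poly(N)\cdot4^k$-time algorithm with the following property. Given a $\GapCut$ instance and an integer $1\le k\le c\sqrt N$, it outputs a number $\tau$ and a free game $V$. Each player has $\Theta(N/k)$ questions and $q=2^k$ answers, and all payoffs are in $\{0,1\}$. With probability $1-o(1)$,
\[
\omega(V)\ \begin{cases}\ \ge\ \tau+ck/\sqrt N&\text{in the YES case,}\\ \ \le\ \tau-ck/\sqrt N&\text{in the NO case.}\end{cases}
\]
\end{theorem}

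\begin{corollary}\label{cor:game}
Assume Gap-ETH. For every efficiently computable choice of $k$ in Theorem~\ref{thm:game}, no algorithm estimates the value of free games of size $n$ with $q=2^k$ answers within $\eps=ck/(2\sqrt N)$ in time $\poly(n)\cdot2^{o(\log^2q/\eps^2)}$.
\end{corollary}

\begin{proof}
We have $\log^2q/\eps^2=\Theta(N)$ and $n=\Theta(4^kN^2/k^2)=2^{O(\sqrt N)}$. Apply Proposition~\ref{prop:source}.
\end{proof}

When $k\ge a\log N$ for a constant $a>0$, we have $\log n=\Theta(k)$, so the bound reads $n^{\Omega(\log n/\eps^2)}$. As $k$ decreases from $c\sqrt N$ to $a\log N$, the error $\eps$ decreases from a constant to $n^{-1/(4+4a)+o(1)}$. This gives the second statement of Theorem~2.

For comparison, we recall the sampling algorithm of \cite{GGR98,AIM14} in the form that matches our bound.

\begin{proposition}\label{prop:upper}
The value of a free game of size $n$ with at most $q$ answers per player can be estimated within $\eps$, with probability $2/3$, in time $\poly(n)\cdot2^{O(\log^2q/\eps^2)}$.
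\end{proposition}

\begin{proof}
Sample $r=O(\log q/\eps^2)$ of Alice's questions. For each of the $q^r$ tuples of answers, let Bob respond optimally to the sample, and let Alice respond optimally to Bob. Output the best value found, which is at most $\omega(V)$. Consider the tuple given by an optimal strategy of Alice. For each question of Bob, the expected largest sampling error over his $q$ answers is $O(\sqrt{\log q/r})$, by Hoeffding's inequality. His expected loss is at most twice this, and Markov's inequality completes the proof.
\end{proof}

\subsection{The noisy game}

Add fewer than $k$ isolated vertices so that $k$ divides $N$. Now $N/4\le M\le\Delta N/2$. Let $L$ be the Laplacian of $J$, and put $K=L/(2\Delta)$. Since $0\preceq K\preceq I$, the matrix
\[
\Sigma=\begin{pmatrix}I&K\\K&I\end{pmatrix}
\]
is positive semidefinite. For $z=(x,x')\in\{\pm1\}^{2N}$, define $\sigma(z)\ge0$ by
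\[
\sigma(z)^2=\frac{z^\top\Sigma z}{2N}=1+\frac{x^\top Kx'}N\le2 .
\]
Because $K\succeq0$, the maximum of $x^\top Kx'$ is attained with $x=x'$. Also $x^\top Lx$ is four times the size of the cut $x$. Hence $\sigma^*=\max_z\sigma(z)$ satisfies $(\sigma^*)^2=1+2M\mc(J)/(\Delta N)$. Put $\sigma_\alpha=\sqrt{1+2M\alpha/(\Delta N)}$ and $\theta=\eta/(6\Delta)$. Then
\begin{equation}\label{eq:sigma}
\sigma^*\ge\sigma_\alpha\ \text{ in the YES case,}
\qquad
\sigma^*\le\sigma_\alpha-\theta\ \text{ in the NO case.}
\end{equation}

For $T>0$, let $\clip(u)$ be the point of $[-T,T]$ nearest to $u$, and let $\psi(u)=u-\clip(u)$. For a standard Gaussian $Z$, put $v(T)=\frac12\E[\psi(Z)^2e^{|\psi(Z)|}]$. This tends to $0$ as $T\to\infty$. Choose the constants
\[
\zeta=c_0\theta/8,\qquad\Lambda=\lceil4/\zeta^2\rceil,\qquad\beta=4/\zeta,
\]
and then choose $T$ so that $2\beta^2v(T)\le1$.

Split the $2N$ coordinates into $m=2N/k$ consecutive blocks of length $k$. Each block lies in one half of the coordinates. Let $m'=\Lambda m$, so that $km'=2\Lambda N$.
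\begin{itemize}
\item Alice receives $i\in[m]$ and answers $a\in\{\pm1\}^k$. Thus her strategy is a vector $z\in\{\pm1\}^{2N}$ with blocks $z_1,\dots,z_m$.
\item Bob receives $j\in[m']$ and answers $b\in[q]$. For each pair $(j,b)$, we draw an independent vector $r^{j,b}\sim\mathcal N(0,\Sigma)$, with blocks $r^{j,b}_1,\dots,r^{j,b}_m$.
\item The payoff is $V_0(i,j,a,b)=\frac12+\frac1{2T}\clip\bigl(\langle r_i^{j,b},a\rangle/\sqrt k\bigr)\in[0,1]$.
\end{itemize}

For a strategy $z$, write $Z_i^{j,b}=\langle r_i^{j,b},z_i\rangle/\sqrt k$ and
\[
F_j(z)=\max_b\frac1{\sqrt m}\sum_i\clip(Z_i^{j,b}),
\qquad
H_j(z)=\max_b\frac1{\sqrt m}\sum_iZ_i^{j,b}.
\]
Optimizing Bob's answer separately for each question gives
\begin{equation}\label{eq:value}
\omega(V_0)=\frac12+\frac1{2T\sqrt m}\,\max_z\frac1{m'}\sum_jF_j(z).
\end{equation}

\subsection{The value of the game}

We first analyze the game without clipping.

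\begin{lemma}\label{lem:unclipped}
With probability $1-o(1)$, every $z$ satisfies $\bigl|\frac1{m'}\sum_jH_j(z)-\sigma(z)\gamma_q\bigr|\le\zeta\sqrt k$.
\end{lemma}

\begin{proof}
Fix $z$. The variables $m^{-1/2}\sum_iZ_i^{j,b}=\langle r^{j,b},z\rangle/\sqrt{2N}$ are independent over $(j,b)$, with law $\mathcal N(0,\sigma(z)^2)$. So the average of the $H_j(z)$ has mean $\sigma(z)\gamma_q$, and it is a $\sqrt{2/m'}$-Lipschitz function of $m'q$ standard Gaussians. By Proposition~\ref{prop:gauss}, the bound fails with probability at most $2e^{-\zeta^2km'/4}\le2e^{-2N}$. Take a union bound over the $4^N$ strategies.
\end{proof}

Next we bound the effect of clipping. This is where we use that the diagonal blocks of $\Sigma$ are identity matrices.

\begin{lemma}\label{lem:clipping}
Suppose $k\le\sqrt N/(2\beta)$. With probability $1-o(1)$, every $z$ satisfies $\frac1{m'}\sum_j|F_j(z)-H_j(z)|\le\zeta\sqrt k$.
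\end{lemma}

\begin{proof}
Fix $z$, and put $Q^{j,b}=m^{-1/2}\sum_i\psi(Z_i^{j,b})$ and $R_j=\max_b|Q^{j,b}|$. Then $|F_j(z)-H_j(z)|\le R_j$.

For a standard Gaussian $Z$, the variable $\psi(Z)$ has mean zero. Using $e^u\le1+u+\frac12u^2e^{|u|}$, we get
\[
\E e^{s\psi(Z)}\le e^{s^2v(T)}\qquad\text{for }|s|\le1 .
\]
Let $\lambda=\beta\sqrt k$. The assumption on $k$ gives $2\lambda/\sqrt m\le1$. For fixed $(j,b)$, the $m/2$ variables $Z_i^{j,b}$ from either half are independent standard Gaussians. Applying the Cauchy--Schwarz inequality to the two halves,
\[
\E e^{\pm\lambda Q^{j,b}}\le\exp\Bigl(\frac m2\cdot\frac{4\lambda^2}m\,v(T)\Bigr)=e^{2\beta^2v(T)k}\le e^k .
\]
Summing over $b$ and the two signs gives $\E e^{\lambda R_j}\le2qe^k\le e^{3k}$. The $R_j$ are independent, so
\[
\Pr\Bigl[\sum_jR_j\ge\zeta\sqrt k\,m'\Bigr]\le e^{-\beta\zeta km'}e^{3km'}=e^{-km'}\le e^{-2N}.
\]
A union bound over the $4^N$ strategies completes the proof.
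\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
By Lemmas~\ref{lem:unclipped} and~\ref{lem:clipping}, the maximum in \eqref{eq:value} is within $2\zeta\sqrt k$ of $\sigma^*\gamma_q$. By \eqref{eq:standard}, $\theta\gamma_q\ge8\zeta\sqrt k$. Define
\[
\tau=\frac12+\frac{\sigma_\alpha\gamma_q-4\zeta\sqrt k}{2T\sqrt m},
\qquad
g=\frac\zeta T\sqrt{\frac km}=\Theta\Bigl(\frac k{\sqrt N}\Bigr).
\]
By \eqref{eq:sigma}, $\omega(V_0)\ge\tau+g$ in the YES case and $\omega(V_0)\le\tau-g$ in the NO case.

It remains to make the payoffs Boolean. Replace each question by $t=\lceil6T^2/\zeta^2\rceil$ copies. A strategy on the copies is a randomized strategy in the original game, so the value does not change. Now replace each payoff by an independent bit with the same mean, and call the result $V$.

For a fixed pair of strategies, the new payoff is an average of $t^2mm'$ independent bits. By Proposition~\ref{prop:mcd}, it deviates from its mean by $g/2$ with probability at most
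\[
2e^{-g^2t^2mm'/2}\le2e^{-3tkm'}.
\]
There are $q^{t(m+m')}\le e^{2tkm'}$ pairs of strategies. So $|\omega(V)-\omega(V_0)|\le g/2$ with probability $1-o(1)$.

Finally, it suffices to compute $\tau$ and the payoffs of $V_0$ within $g/10$, which leaves a margin of at least $g/4$. Sampling the Gaussians and evaluating $\gamma_q$ to this precision takes time $\poly(N)\cdot4^k$.
\end{proof}

\appendix

\section{Lower bounds for the cut norm, minimum bisection and correlation clustering}

The cut norm of a matrix $A$ is $\max_{R,C}|\sum_{i\in R,j\in C}A_{ij}|$, over all sets $R$ of rows and $C$ of columns. A bisection is a cut with two equal parts. The correlation clustering cost of a graph is the minimum, over all partitions of its vertices, of the number of non-edges inside parts plus the number of edges between parts.

\begin{theorem}\label{thm:other}
Assume Gap-ETH. None of the following can be estimated within $\eps n^2$ in time $\poly(n)\cdot2^{o(1/\eps^2)}$: the cut norm of a matrix in $[-1,1]^{n\times n}$, the minimum bisection size of an $n$-vertex simple graph, and the correlation clustering cost of an $n$-vertex simple graph.
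\end{theorem}

\begin{proof}
Use the construction of Section~\ref{sec:cut} with $D=M$, and let $B$ be the matrix with rows $B_y$. By \eqref{eq:gap}, the values of $\Phi^*$ in the two cases lie on opposite sides of a known threshold, with margin $\Omega(M^{3/2})$. For each problem we build an instance with $n=\Theta(M)$ and margin $\Omega(M^{3/2})$. Taking $\eps=\Theta(1/\sqrt M)$ then proves the claim.

\paragraph{Cut norm.} As in \cite{AN06}, we reduce to a matrix with zero row and column sums:
\[
A=\frac1\Delta\begin{pmatrix}B&-B\\-B&B\end{pmatrix},
\]
padded with zeros to be square. Its submatrix sums are exactly the values $y^\top Bx/\Delta$ with $x,y$ having entries in $\{0,\pm1\}$. So its cut norm is $\Phi^*/\Delta$.

\paragraph{Minimum bisection.} By Lemma~\ref{lem:weighted}, a maximum cut of $w$ is a bisection, and so is its blow-up. The rounding in the proof of Theorem~\ref{thm:cut} preserves every cut. Hence the largest bisection of $G$ has the gap stated in that theorem. The minimum bisection size of the complement of $G$ is $n^2/4$ minus this quantity.

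\paragraph{Correlation clustering.} For symmetric weights $S_{uv}\in[-1,1]$ and a partition $\mathcal C$, let $\val_S(\mathcal C)$ be the total weight of the pairs inside parts. If $S$ is $+1$ on the edges of a graph and $-1$ on its non-edges, then the cost of $\mathcal C$ is the number of edges minus $\val_S(\mathcal C)$. So it suffices to give a gap for the maximum of $\val$.

Let $U=X_1\cup Y_1$ and $n_1=|U|$. Put weight $B_y(u)/\Delta$ between $y\in Y_1$ and $u\in X_1$; these weights sum to zero. Add two sets $A_1,A_2$ of $3n_1$ vertices each. Put weight $-1$ between $A_1$ and $A_2$, and weight $+1$ between $A_1\cup A_2$ and $U$. All other weights are $0$.

The vertices of $A_i$ are interchangeable and have no weight among them, so some optimal partition keeps each $A_i$ within one part. If $A_1$ and $A_2$ share a part, the value is at most $-9n_1^2+6n_1^2+n_1^2/2<0$, which is not optimal. A vertex of $U$ in neither of their parts could join $A_1$, gaining $3n_1$ and losing at most $n_1$. Thus the optimum has two parts, and
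\[
\max_{\mathcal C}\val_S(\mathcal C)=3n_1^2+\max_{z\in\{\pm1\}^U}\sum_{u<v\in U}S_{uv}\frac{1+z_uz_v}2=3n_1^2+\frac{\Phi^*}{2\Delta}.
\]

Replace each vertex by $t$ copies, with weight $0$ between copies of one vertex. As before, picking a random copy of each vertex shows that this multiplies the optimum by exactly $t^2$. Round each weight $S_{uv}$ independently to a sign $S'_{uv}$ with the same mean, and let $n=7tn_1$. By Proposition~\ref{prop:mcd} and a union bound, with probability $1-o(1)$,
\[
\Bigl|\sum_{u<v}(S'_{uv}-S_{uv})z_uz_v\Bigr|\le n^{3/2}\qquad\text{for all }z\in\{\pm1\}^n .
\]
Given a partition $\mathcal C$, assign an independent uniform sign to each part. Then $\E[z_uz_v]$ is $1$ if $u$ and $v$ share a part, and $0$ otherwise. Hence $|\val_{S'}(\mathcal C)-\val_S(\mathcal C)|\le n^{3/2}$ for every $\mathcal C$. This error is $O(t^{3/2}M^{3/2})$, while the margin is $\Omega(t^2M^{3/2})$. A large constant $t$ completes the proof.
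\end{proof}

\begin{thebibliography}{BGGLT19}
\small
\bibitem[AA07]{AA07} N.~Ailon and N.~Alon. Hardness of fully dense problems. \emph{Information and Computation}, 2007.
\bibitem[AIM14]{AIM14} S.~Aaronson, R.~Impagliazzo, and D.~Moshkovitz. AM with multiple Merlins. \emph{CCC}, 2014.
\bibitem[AKK99]{AKK99} S.~Arora, D.~Karger, and M.~Karpinski. Polynomial time approximation schemes for dense instances of NP-hard problems. \emph{JCSS}, 1999.
\bibitem[AN06]{AN06} N.~Alon and A.~Naor. Approximating the cut-norm via Grothendieck's inequality. \emph{SIAM J. Comput.}, 2006.
\bibitem[BBC04]{BBC04} N.~Bansal, A.~Blum, and S.~Chawla. Correlation clustering. \emph{Machine Learning}, 2004.
\bibitem[BGGLT19]{BGGLT19} V.~Bhattiprolu, M.~Ghosh, V.~Guruswami, E.~Lee, and M.~Tulsiani. Approximability of $p\to q$ matrix norms: generalized Krivine rounding and hypercontractive hardness. \emph{SODA}, 2019.
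\bibitem[BH13]{BH13} F.~Brand\~ao and A.~Harrow. Quantum de Finetti theorems under local measurements with applications. \emph{STOC}, 2013.
\bibitem[BK99]{BK99} P.~Berman and M.~Karpinski. On some tighter inapproximability results. \emph{ICALP}, 1999.
\bibitem[BK26]{BK26} I.~Bender and R.~Krauthgamer. Optimal sample complexity for Max-Cut. arXiv:2611.03205, 2026.
\bibitem[BRS15]{BRS15} J.~Bri\"et, O.~Regev, and R.~Saket. Tight hardness of the non-commutative Grothendieck problem. \emph{FOCS}, 2015.
\bibitem[Din07]{Din07} I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM}, 2007.
\bibitem[Din16]{Din16} I.~Dinur. Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC TR16-128, 2016.
\bibitem[FdlV96]{FdlV96} W.~Fernandez de la Vega. MAX-CUT has a randomized approximation scheme in dense graphs. \emph{Random Structures \& Algorithms}, 1996.
\bibitem[FK99]{FK99} A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica}, 1999.
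\bibitem[FLM77]{FLM77} T.~Figiel, J.~Lindenstrauss, and V.~Milman. The dimension of almost spherical sections of convex bodies. \emph{Acta Math.}, 1977.
\bibitem[FLP16]{FLP16} D.~Fotakis, M.~Lampis, and V.~Paschos. Sub-exponential approximation schemes for CSPs: from dense to almost sparse. \emph{STACS}, 2016.
\bibitem[GGR98]{GGR98} O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{J. ACM}, 1998.
\bibitem[GHP26]{GHP26} S.~Garg, S.~He, and P.~A.~Papakonstantinou. Query lower bounds for correlation clustering under memory constraints. arXiv:2605.23104, 2026.
\bibitem[Gol26]{Gol26} N.~Golowich. Preprint on the fine-grained complexity of approximate Nash equilibria and free games, 2026. Cited from memory.
\bibitem[IPZ01]{IPZ01} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{JCSS}, 2001.
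\bibitem[JKR19]{JKR19} V.~Jain, F.~Koehler, and A.~Risteski. Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective. \emph{STOC}, 2019.
\bibitem[KKS15]{KKS15} M.~Kapralov, S.~Khanna, and M.~Sudan. Streaming lower bounds for approximating MAX-CUT. \emph{SODA}, 2015.
\bibitem[MR17]{MR17} P.~Manurangsi and P.~Raghavendra. A birthday repetition theorem and complexity of approximating dense CSPs. \emph{ICALP}, 2017.
\bibitem[MS08]{MS08} C.~Mathieu and W.~Schudy. Yet another algorithm for dense max cut: go greedy. \emph{SODA}, 2008.
\bibitem[PY91]{PY91} C.~Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \emph{JCSS}, 1991.
\bibitem[Yar14]{Yar14} G.~Yaroslavtsev. Going for speed: sublinear algorithms for dense $r$-CSPs. arXiv preprint, 2014.
\end{thebibliography}

\end{document}
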